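\documentclass[reqno]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{MainThm}{Theorem}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{exmp}[Thm]{Example}
\newtheorem{prob}[Thm]{Problem}

\theoremstyle{remark}
\newtheorem{Cla}{Claim}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakh}{\mathfrak{h}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\diag}{\operatorname{diag}}
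\newcommand{\adj}{\operatorname{adj}}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title[Rigidity of holomorphic vector fields]{Topological rigidity of holomorphic vector fields in dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every dimension $n\ge3$ and degree $d\ge2$, we find a non-empty open set of polynomial vector fields on $\C^n$ whose foliations on $\PP^n$ are determined by their topology, up to projective transformations and complex conjugation. Nothing is assumed about the second foliation or about the homeomorphism. The same is proved for an open set of foliations of degree $d$ on $\PP^n$, and there is a local version for all germs of vector fields whose initial part lies in a certain open set. A topological equivalence is first shown to be transversely holomorphic or antiholomorphic by passing to the closure of its holonomy morphism, as \'Alvarez L\'opez and Masa did for Riemannian pseudogroups. It is then replaced with a holomorphic equivalence by analytic continuation. For germs, this second step works for every isolated singularity in dimension at least three.
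\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}\label{s:intro}

We study the rigidity of holomorphic foliations by curves under arbitrary homeomorphisms. A \emph{topological equivalence} between two such foliations is a homeomorphism of the ambient spaces that matches their singular sets and their leaves. Complex conjugation of the coordinates is always a topological equivalence between a foliation $\FF$ and another one, denoted by $\overline{\FF}$. Accordingly, a foliation $\FF$ on $\PP^n=\C\PP^n$ will be called \emph{rigid} if every holomorphic foliation on $\PP^n$ topologically equivalent to it is the image of $\FF$ or $\overline{\FF}$ by a projective transformation. A germ $v$ of holomorphic vector field at $0\in\C^n$ will be called \emph{rigid} if every germ topologically equivalent to it is \emph{analytically equivalent} to $v$ or $\bar v$; that is, equal to one of them up to a local biholomorphism and a non-vanishing holomorphic factor.

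Ilyashenko's rigidity paradigm predicts that generic polynomial vector fields, in any dimension, are determined by the topology of their foliations. It is stated in \cite[Section~1.1]{IM} as a heuristic principle, which had been proved in that form only for certain linear vector fields. As far as we know, no non-linear example has been given in dimension $n\ge3$, even for the weaker property of \emph{total rigidity}, which allows finitely many analytic classes in a topological class. We show that examples exist in all these dimensions and in all degrees, and that they fill open sets.

\begin{MainThm}\label{mt:polynomial}
For all $n\ge3$ and $d\ge2$, there is a non-empty open set $\UU^-$ of homogeneous vector fields of degree $d$ on $\C^n$ with the following property. If the part of highest degree of a polynomial vector field belongs to $\UU^-$, then its foliation $\FF$ on $\PP^n$ is rigid. Moreover, a foliation that is topologically equivalent to $\FF$ and leaves the hyperplane at infinity invariant is affinely equivalent to $\FF$ or $\overline{\FF}$.
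\end{MainThm}

\begin{MainThm}\label{mt:projective}
For all $n\ge3$ and $d\ge2$, the space of foliations by curves of degree $d$ on $\PP^n$ has a non-empty open subset consisting of rigid foliations.
\end{MainThm}

The first result of this kind is due to Ilyashenko \cite{Il}. It concerns generic polynomial vector fields on $\C^2$, and assumes that the second foliation is close to the first one and the homeomorphism is close to the identity. Its genericity conditions were relaxed in \cite{Sh}, \cite{Na}, \cite{LSS}. For generic quadratic vector fields on $\C^2$, total rigidity was proved by Ilyashenko--Moldavskis \cite{IM}, and uniqueness of the affine class by Ram\'irez \cite{Ra}. In higher dimension, the closest work is that of Loray--Rebelo \cite{LR}. For all $n,d\ge2$, they construct an open set of foliations that are rigid with respect to homeomorphisms close to the identity. Theorem~\ref{mt:projective} has no restriction of that type.

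We do not prove that our open sets are dense, so the generic form of the paradigm remains open for $n\ge3$ (Problem~\ref{pb:dense}). On $\PP^2$, rigid foliations are not dense among all foliations, because the Jouanolou foliations are structurally stable \cite{AD}, \cite{Ge}.

Rigidity also occurs in arbitrarily small neighborhoods of a singular point.

\begin{MainThm}\label{mt:germs}
For all $n\ge3$ and $d\ge2$, there is a non-empty open set $\UU^+$ of homogeneous vector fields of degree $d$ on $\C^n$ such that every germ of holomorphic vector field whose part of lowest degree belongs to $\UU^+$ is rigid.
\end{MainThm}

This is false for $d=1$ (Example~\ref{ex:linear}), where the generic topological classification is that of \cite{Gu}, \cite{CKP}, \cite{Ch}. In dimension two, topological equivalences of generic germs preserve the projective holonomy \cite{MM}, but there are topologically trivial deformations that change the analytic type \cite{Ma}. For degenerate singularities in higher dimension, the basic known fact is the topological invariance of the Milnor number \cite{CLS}. For the germs of Theorem~\ref{mt:germs}, the whole analytic type is a topological invariant, up to conjugation.

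The plan of the proofs comes from the work of \'Alvarez L\'opez and Masa on Riemannian foliations \cite{AM}. They show that a continuous morphism between complete Riemannian pseudogroups extends to their closures. There it induces continuous homomorphisms of local Lie groups, and so it is smooth along the orbit closures. With this transverse regularity at hand, they improve a foliated map by moving it along the leaves. Our pseudogroups contain contractions and preserve no metric, so their theorem does not apply. But its mechanism survives, with Weierstrass' theorem in place of the compactness properties of isometries.

\begin{MainThm}\label{mt:morphisms}
An \'etal\'e morphism $\Phi:\HH\to\HH'$ between holomorphic pseudogroups generates an \'etal\'e morphism between their closures. The maps of $\Phi$ are real analytic local diffeomorphisms at all points where the infinitesimal transformations of the closure of $\HH$ span the real tangent space.
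\end{MainThm}

The use of flows in the closure of a holomorphic pseudogroup to study conjugacies goes back to \cite{Il}, \cite{Sh}, \cite{Na}, \cite{LR}, and Theorem~\ref{mt:morphisms} is a convenient form of that principle. The main new step is the leafwise one, which has to produce a holomorphic map far from any perturbative situation.

\begin{MainThm}\label{mt:local}
Let $v$ and $v'$ be germs of holomorphic vector fields with an isolated zero at $0\in\C^n$, $n\ge3$. If there is a transversely holomorphic topological equivalence between them, then they are analytically equivalent.
\end{MainThm}

\begin{MainThm}\label{mt:global}
Let $\FF$ and $\FF'$ be foliations by curves on $\PP^n$, $n\ge3$, with finite singular sets, and suppose that $\FF$ has a non-algebraic leaf. If there is a transversely holomorphic topological equivalence between them, then they are projectively equivalent.
\end{MainThm}

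The version of Theorem~\ref{mt:global} for deformations belongs to G\'omez-Mont's theory \cite{GM}, and rests on the vanishing of a first cohomology group. We also begin with such a vanishing, and then use the fact that a Stein manifold of dimension $4$ has no homology in degree $5$.

Sections~\ref{s:foliations} and~\ref{s:morphisms} fix the terminology and prove Theorem~\ref{mt:morphisms}. Section~\ref{s:two} gives an open condition under which \'etal\'e morphisms are holomorphic or antiholomorphic. Theorems~\ref{mt:local} and~\ref{mt:global} are proved in Sections~\ref{s:sliding} and~\ref{s:equivalences}. The open sets are built in Sections~\ref{s:hypersurface}--\ref{s:open}, and Theorems~\ref{mt:polynomial}--\ref{mt:germs} are deduced in Section~\ref{s:rigidity}. The construction borrows two ideas from \cite{LR}: iterated commutators renormalized by a contraction (see also \cite{Gh}), and the perturbation of a foliation whose leaves accumulate on an invariant line. All that is needed about them is proved here. The paper closes with some examples and questions.

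\section{Foliations by curves}\label{s:foliations}

The radial vector field of any $\C^N$ is denoted by $R$, and $\pi:\C^N\sm\{0\}\to\PP^{N-1}$ is the canonical projection. A foliation of degree $d$ on $\PP^n$ is given by a homogeneous vector field $v$ of degree $d$ on $\C^{n+1}$, up to a constant factor and the addition of a polynomial multiple of $R$. It is denoted by $\FF_v$. The $(n-1)$-form
\begin{equation}\label{e:omega}
\omega=\iota_R\,\iota_v\,(dx_0\wedge\dots\wedge dx_n)
\end{equation}
has homogeneous coefficients of degree $d+1$. It vanishes exactly on the cone over $\Sing\FF_v$, and elsewhere its kernel is tangent to the cones over the leaves. Outside the singular set, the determinant of the normal bundle of $\FF_v$ is $\OO(d+n)$. A leaf is \emph{algebraic} if it is contained in an algebraic curve.

A singular point is \emph{hyperbolic} if the eigenvalues of a local generator are non-zero and pairwise linearly independent over $\R$. A \emph{separatrix} is an irreducible germ of invariant analytic curve through a singular point. At a hyperbolic point, there is exactly one separatrix tangent to each eigendirection, it is smooth, and there are no other separatrices (see e.g. \cite{LS}). If all singular points of $\FF_v$ are hyperbolic, then their number is $1+d+\dots+d^n$.

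No leaf is a bounded subset of an affine chart. Otherwise the corresponding solution of a polynomial vector field would be entire, bounded and non-constant.

Let $\theta$ be a topological equivalence between $\FF$ and $\FF'$. Since a leaf meets a flow box in countably many plaques, $\theta$ locally maps plaques to plaques, and induces local homeomorphisms between transversals. We say that $\theta$ is \emph{transversely holomorphic} at a regular point $p$ if $y\circ\theta$ is holomorphic around $p$, where $y$ is a holomorphic submersion defining $\FF'$ around $\theta(p)$. The induced map between transversals is then biholomorphic. The points with this property form an open saturated set. By Riemann's extension theorem, if the property holds outside a nowhere dense analytic subset of an open set of regular points, then it holds on all of that open set.

\section{Morphisms of holomorphic pseudogroups}\label{s:morphisms}

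A pseudogroup $\HH$ acting on a complex manifold $T$ is \emph{holomorphic} if it consists of biholomorphisms. It is \emph{closed} if it contains every biholomorphism that is a locally uniform limit of its elements. The \emph{closure} $\overline{\HH}$ is the smallest closed holomorphic pseudogroup containing $\HH$. The inverses of a sequence converging to a biholomorphism converge as well. Hence any open or closed $\HH$-invariant set is $\overline{\HH}$-invariant. If $T_0$ is open and invariant, then the restriction of $\overline{\HH}$ to $T_0$ is contained in the closure of $\HH|_{T_0}$.

A holomorphic vector field $X$ is identified with the real vector field of the equation $\dot z=X(z)$. It is an \emph{infinitesimal transformation} of $\overline{\HH}$ if its local flow $\exp tX$, $t\in\R$, belongs to $\overline{\HH}$. Those defined on an open set $U$ form a set $\frakg(U)$. The convergence of Euler's polygonal method gives the following criterion.

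\begin{Lem}\label{l:Euler}
Let $U\subset T$ be open, where $T$ is an open subset of $\C^m$. Suppose that $h_k\in\overline{\HH}$ is defined on $U$, that $0<\epsilon_k\to0$, and that $(h_k-\id)/\epsilon_k\to X$ locally uniformly. Then $X\in\frakg(U)$.
\end{Lem}

\begin{proof}
Around any point, and for small $t>0$, the iterates $h_k^{\lfloor t/\epsilon_k\rfloor}$ converge to $\exp tX$.
\end{proof}

Applying this locally to $\exp\epsilon X\circ\exp\epsilon Y$, we see that $\frakg(U)$ is a real vector space. It is closed under locally uniform limits, and the maps of $\overline{\HH}$ carry infinitesimal transformations to infinitesimal transformations.

Following Haefliger \cite{Ha} (see also \cite{AM}), an \emph{\'etal\'e morphism} $\Phi:\HH\to\HH'$ is generated by a family of homeomorphisms from open subsets of $T$ onto open subsets of $T'$, whose domains cover $T$, and such that $\psi\circ h\circ\phi^{-1}\in\HH'$ for all $h\in\HH$ and all $\phi,\psi$ in the family. A topological equivalence induces an \'etal\'e morphism from any pseudogroup of holonomy maps of the first foliation to the holonomy pseudogroup of the second one.

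\begin{proof}[Proof of Theorem~\ref{mt:morphisms}]
Consider the local bi\-holo\-mor\-phisms $h$ of $T$ such that $\psi\circ h\circ\phi^{-1}\in\overline{\HH'}$ for all $\phi,\psi\in\Phi$. They form a pseudogroup containing $\HH$. It is closed, because composition with $\psi$ and $\phi^{-1}$ preserves locally uniform convergence, and locally uniform limits of holomorphic maps are holomorphic. So it contains $\overline{\HH}$, which is the first assertion.

Let $X$ be an infinitesimal transformation of $\overline{\HH}$ defined around $p$, and let $\phi\in\Phi$ be defined at $p$. Then $h'_t=\phi\circ\exp tX\circ\phi^{-1}$ is a continuous local one-parameter group of holomorphic maps. It is the flow of a holomorphic vector field $X'$, by the classical averaging argument \cite{BM}. Indeed, in a chart, $M=\delta^{-1}\int_0^\delta h'_s\,ds$ is biholomorphic around $\phi(p)$ if $\delta$ is small, and $M\circ h'_t=\delta^{-1}\int_t^{t+\delta}h'_s\,ds$ is $C^1$ in $t$. Thus $h'_t$ is the flow of $X'=(DM)^{-1}(h'_\delta-\id)/\delta$.

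Suppose that the values at $p$ of the infinitesimal transformations $X_1,\dots,X_r$ form a real basis of the tangent space. The equality
$$
\phi(\exp t_1X_1\circ\dots\circ\exp t_rX_r(p))=\exp t_1X'_1\circ\dots\circ\exp t_rX'_r(\phi(p))
$$
shows that $\phi$ is real analytic around $p$. Its rank is constant there because it is equivariant and these flows are locally transitive. The rank is maximal because $\phi$ is injective.
\end{proof}

\begin{Cor}\label{c:J}
On the open set where the infinitesimal transformations span the tangent space, the complex structure of $T'$ pulls back by $\Phi$ to a real analytic tensor $J'$, with $J'^2=-1$, which is invariant by $\overline{\HH}$.
\end{Cor}

The maps of $\Phi$ are holomorphic where $J'$ is multiplication by $i$, and antiholomorphic where it is multiplication by $-i$.

\section{Pseudogroups generated by two maps close to the identity}\label{s:two}

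Fix $m\ge1$. Two cases will be treated at once.
\begin{itemize}
\item In the \emph{plain} case, the space is $\C^m$ with coordinates $z=(z_1,\dots,z_m)$. We consider matrices $A=\diag(\mu_1,\dots,\mu_m)$, and set $E=\emptyset$.
\item In the \emph{marked} case, the space is $\C^{m+1}$ with coordinates $(z,w)$. We consider matrices $A=\diag(\mu_1,\dots,\mu_m,\nu)$, and all maps are required to preserve $E=\{w=0\}$.
\end{itemize}
We use the maximum norm. Let $D_r$ be the open polydisk of radius $r$ centered at $0$, let $\|\cdot\|$ be the supremum norm on $D_1$, and let $\partial_j=\partial/\partial z_j$.

A finite family of complex numbers is called \emph{separated} if these numbers and their conjugates are all different; in particular, none is real. The matrix $A$ is called \emph{admissible} if:
\begin{itemize}
\item[(A)] $\|A-\id\|<10^{-3}$.
\item[(B)] Its eigenvalues have different moduli. The largest modulus $a$ and the smallest one $b$ satisfy $a<1$ and $a^2<b$. In the marked case, $b=|\nu|$.
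\item[(C)] The numbers $1/\mu_j$, together with the numbers $\mu_l/\mu_j$ such that $|\mu_l|>|\mu_j|$, form a separated family.
\end{itemize}
These conditions define a non-empty open set of diagonal matrices.

Fix an admissible $A_0$. Let $(f,g)$ be a pair of holomorphic maps on $D_4$ in a small uniform neighborhood $\WW$ of $(A_0,\id)$. Then $f$ has a fixed point $p$ close to $0$, and $Df(p)=C^{-1}AC$, where $A$ is admissible and $C$ is close to the identity and has diagonal entries equal to $1$. Since $a^2<b$, the sequence $A^{-k}C(f^k-p)$ converges on $D_3$ to a map $L$ close to the identity, and $L\circ f=A\circ L$. This is the usual linearization of $f$. It depends continuously on $f$, and holomorphically on holomorphic parameters. In the marked case, $L$ preserves $E$, since $p\in E$ and $C$ preserves $E$.

The \emph{normal form} of $(f,g)$ is $(A,L\circ g\circ L^{-1})$. We take $\WW$ so small that the normal form is defined and injective on $D_2$, its second map is within $1/16$ of the identity on $D_1$, and $L(D_{1/2})\subset D_1$.

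Suppose that the pair is in normal form. In the plain case, set $g_0=g$. In the marked case, write
$$
g(z,w)=\bigl(g_0(z)+O(w),\ w\,e^{\beta(z)}+O(w^2)\bigr)\;.
$$
Let $G=Dg_0(0)$, and let $e_1$ be the first vector of the canonical basis.

\begin{Def}\label{d:nondeg}
A pair in $\WW$ is \emph{non-degenerate} if its normal form satisfies the following conditions:
\begin{itemize}
\item[(i)] No coordinate of $g_0(0)$ and no entry of $G^{-1}$ is zero.
\item[(ii)] In the marked case, $\delta=-d\beta_0(G^{-1}e_1)$ is not zero, and the numbers $\kappa_j=\mu_j\,\nu^{-\delta_j/\delta}$ form a separated family. Here $\delta_1,\dots,\delta_m$ are the diagonal entries of the derivative at $0$ of $z\mapsto Dg_0(z)^{-1}e_1$, and the principal branch of $\log\nu$ is used.
\end{itemize}
\end{Def}

Non-degeneracy is an open condition in $\WW$.

\begin{Prop}\label{p:two}
Let $\HH$ be the pseudogroup on $D_3$ generated by a non-degenerate pair.
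\begin{itemize}
\item[(i)] For any \'etal\'e morphism from $\HH|_{D_3\sm E}$ to a holomorphic pseudogroup, either all of its maps are holomorphic on $D_{1/2}\sm E$, or all of them are antiholomorphic there.
\item[(ii)] In the plain case, every orbit that meets $D_{1/2}$ is dense in $D_{1/2}$.
\end{itemize}
\end{Prop}

\begin{proof}
We work with the normal form $(A,g)$ and prove both assertions on $D_1$. For a vector field $Y$, let $KY=A^{-1}Y\circ A$ be its pull-back by $A$. The monomial vector fields are eigenvectors of $K$; the eigenvalues of $\partial_j$ and $z_l\partial_j$ are $1/\mu_j$ and $\mu_l/\mu_j$. We have $\|KY\|\le\|Y\|/b$. By the Schwarz lemma,
\begin{equation}\label{e:Schwarz}
\|KY\|\le\frac{a^2}{b}\,\|Y\|\qquad\text{if $Y(0)=0$ and $DY(0)=0$}\;.
\end{equation}

\begin{Cla}\label{cl:sequence}
There are maps $\id+Y_k\in\HH$, defined on $D_1$, with $Y_k(0)\ne0$ and $\|Y_k\|\to0$.
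\end{Cla}

Choose $N$ with $1/8\le a^N\le1/4$; thus $b^{-N}\le64$. Let $h=\id+Y\in\HH$ be defined on $D_1$, with $\eta=\|Y\|\le1/16$, and put $\epsilon=10^{-3}$. The derivative of $Y$ is bounded by $2\eta$ on $D_{1/2}$. Hence $h^{-1}$ is defined and $2$-Lipschitz on $D_{3/8}$. For $x\in D_{1/4}$,
$$
|A^{-1}h(Ax)-h(x)|\le|(A^{-1}-\id)Y(Ax)|+|Y(Ax)-Y(x)|\le3\epsilon\eta\;.
$$
Therefore
$$
h^+=A^{-N}\circ h^{-1}\circ A^{-1}\circ h\circ A^{N+1}
$$
is an element of $\HH$ defined on $D_1$, and $\|h^+-\id\|\le384\,\epsilon\eta\le\eta/2$. Moreover $h^+(0)=0$ would give $A^{-1}h(0)=h(0)$, and so $h(0)=0$. The claim follows by iterating this operation, starting from $g$.

Let $\frakh$ be the space of vector fields $X$, defined around $0$, such that both $X$ and $iX$ are infinitesimal transformations of $\overline{\HH}$. It is a complex vector space invariant by $K$.

\begin{Cla}\label{cl:monomial}
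$\frakg(D_1)$ contains all complex multiples of some vector field of the form $\partial_j$ or $z_l\partial_j$.
\end{Cla}

Let $\eta_k=\|Y_k\|$, and write $Y_k=P_k+Q_k$, where $P_k$ is the affine part of $Y_k$ at $0$. Then $\|P_k\|\le2\eta_k$, and $\|K^rQ_k\|\le3\eta_k$ for all $r\ge0$ by~\eqref{e:Schwarz}. On the other hand, $\|K^rP_k\|\to\infty$ as $r\to\infty$, because $P_k(0)\ne0$. Let $r_k$ be the first $r$ with $\|K^rP_k\|\ge\sqrt{\eta_k}$, and let $\epsilon_k$ be the corresponding norm. For large $k$, we have $\epsilon_k\le\sqrt{\eta_k}/b$, and
$$
\id+K^{r_k}Y_k=A^{-r_k}\circ(\id+Y_k)\circ A^{r_k}
$$
is an element of $\HH$ defined on $D_1$. A subsequence of $K^{r_k}Y_k/\epsilon_k$ converges to a non-zero affine vector field $X$, which lies in $\frakg(D_1)$ by Lemma~\ref{l:Euler}.

Since $\eta_k/\epsilon_k\to0$, the monomials occurring in $X$ have eigenvalues of modulus greater than $1$. In the marked case, $X$ is also tangent to $E$. By~(B), these monomials are thus of the form $\partial_j$, or $z_l\partial_j$ with $|\mu_l|>|\mu_j|$. By~(C), a real polynomial can take arbitrary complex values at their eigenvalues. The claim follows by applying real polynomials in $K$ to $X$.

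\begin{Cla}\label{cl:components}
Let $Z\in\frakh$, and let $Z_\rho$ be the component of its affine part in the eigenspace of $K$ with eigenvalue $\rho$. If $|\rho|\ge1$, then $\C Z_\rho\subset\frakg(D_1)$.
\end{Cla}

Take a complex polynomial $q$ with $q(\rho)=1$ that vanishes at the other eigenvalues of $K$ on affine vector fields. For large $r$, the complex multiples of $\rho^{-r}K^rq(K)Z$ belong to $\frakg(D_1)$. These vector fields converge to $Z_\rho$ by~\eqref{e:Schwarz}, proving the claim.

Let $X$ be the monomial of Claim~\ref{cl:monomial}. By Definition~\ref{d:nondeg}-(i), the value at $0$ of $g^*X\in\frakh$ is a non-zero multiple of a column of $G^{-1}$, whose entries are all non-zero. So Claim~\ref{cl:components} gives $\C\partial_j\subset\frakg(D_1)$ for $j=1,\dots,m$.

In the plain case, this proves~(ii), since orbit closures are $\overline{\HH}$-invariant. It also shows that the tensor $J'$ of Corollary~\ref{c:J} is defined and constant on $D_1$. It commutes with $A$, whose eigenvalues form a separated family. Hence $J'$ is complex linear and diagonal, with entries $\pm i$. It also commutes with $G^{-1}$, so all signs are equal. This proves~(i) in the plain case.

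In the marked case, apply Claim~\ref{cl:components} to $Z=g^*\partial_1$ and $\rho=1$. We get $\C Y\subset\frakg(D_1)$, where
$$
Y=\sum_{j=1}^m\delta_jz_j\,\partial_j+\delta\,w\,\partial_w\;.
$$
Since $\delta\ne0$, the tensor $J'$ is defined on $D_1\sm E$, and it does not depend on $z$. For $t=-(\log\nu)/\delta$ and $0<|w|<1$, the germ of $\exp(tY)\circ A$ at $(0,w)$ belongs to $\overline{\HH}$. It fixes this point, and its derivative is $\diag(\kappa_1,\dots,\kappa_m,1)$. As the numbers $\kappa_j$ are separated, we obtain
$$
J'=\diag(\pm i,\dots,\pm i,J_0)
$$
in the frame $(\partial_1,\dots,\partial_m,w\partial_w)$, where $J_0$ is a real linear endomorphism of $\C$. By invariance under the complex flow of $Y$, this matrix is constant on the connected set $D_1\sm E$. So it commutes with the matrix of $Dg(0,w)$ in the same frame, and also with its limit as $w\to0$, which is
$$
\begin{pmatrix}G&0\\ d\beta_0&1\end{pmatrix}\;.
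$$
The block $G$ shows again that the $m$ signs are equal. Then the last row gives $J_0\circ d\beta_0=\pm i\,d\beta_0$ with that sign. Since $\delta\neq0$, the linear form $d\beta_0$ is surjective, and therefore $J'=\pm i$.
\end{proof}

\section{Moving a map along the leaves}\label{s:sliding}

Three classical theorems will be used.
\begin{itemize}
\item If $W$ is a Stein manifold and $Z\subset W$ is an analytic subset of codimension at least $3$, then $H^1(W\sm Z,\OO)=0$ (Scheja \cite{Sc}).
\item The domain of existence of finitely many holomorphic functions, as an unramified Riemann domain over $\C^N$, is a Stein manifold (Cartan--Thullen and Oka \cite{Oka}; see \cite[Section~5.4]{Ho}). This domain is a connected component of the \'etal\'e space of germs of holomorphic maps from $\C^N$ to some $\C^r$.
\item A Stein manifold of complex dimension $k$ has no homology in degrees greater than $k$ (Andreotti--Frankel \cite{AF}).
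\end{itemize}

Fix the following data:
\begin{itemize}
\item Convex open sets $W,W'\subset\C^N$ with $0\in W$.
\item A subset $Z\subset W$ of codimension at least $3$, which is either $\{0\}$ or the trace of a finite union of lines through $0$.
\item A holomorphic vector field $v'$ on $W'$.
\item A continuous map $F:W\sm Z\to W'$ whose image contains no zero of $v'$, and such that $y\circ F$ is holomorphic for every local holomorphic first integral $y$ of $v'$.
\item Holomorphic $q$-forms $\omega$ on $W$ and $\omega'$ on $W'$, where $\omega$ has no zeros outside $Z$.
\end{itemize}
Assume that, for each $x\in W\sm Z$, there are holomorphic first integrals $y_1,\dots,y_q$ of $v'$ around $F(x)$ such that
\begin{equation}\label{e:forms}
\omega'=c'\,dy_1\wedge\dots\wedge dy_q\;,\qquad
\omega=c\,d(y_1\circ F)\wedge\dots\wedge d(y_q\circ F)
\end{equation}
around $F(x)$ and $x$, respectively, for non-vanishing holomorphic functions $c'$ and $c$.

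\begin{Prop}\label{p:sliding}
Under these hypotheses, there are germs at $0$ of a holomorphic map $\psi$ with values in $W'$ and of a holomorphic function $u$, such that $u(0)\ne0$ and $\psi^*\omega'=u\,\omega$.
\end{Prop}

\begin{proof}
Cover the image of $F$ by flow boxes $B_j$ with coordinates $(y^j,t_j)\in\C^{N-1}\times\C$, so that $v'=\partial/\partial t_j$. Each difference $t_j-t_l$ is a first integral of $v'$. Thus the functions $(t_j-t_l)\circ F$ form a holomorphic cocycle on $W\sm Z$. By Scheja's theorem, it is equal to $s_j-s_l$ for some holomorphic functions $s_j$ on $F^{-1}(B_j)$. The functions $t_j\circ F-s_j$ then combine to a continuous function $\tau:W\sm Z\to\C$.

On a small connected open neighborhood $\Omega$ of the graph of $\tau$ in $(W\sm Z)\times\C$, use the complex flow of $v'$ to define
$$
\Psi(x,t)=\exp\bigl((t-\tau(x))\,v'\bigr)(F(x))\;.
$$
In the coordinates of $B_j$, we have $\Psi(x,t)=(y^j\circ F(x),\,t+s_j(x))$. So $\Psi$ is holomorphic. If $\Omega$ is small enough, it follows from~\eqref{e:forms} that
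\begin{equation}\label{e:Psi}
\Psi^*\omega'=u\,\omega
\end{equation}
for a non-vanishing holomorphic function $u$ on $\Omega$. Here $\omega$ is pulled back by the projection $(x,t)\mapsto x$.

Consider the domain of existence of $(\Psi,u,1/u)$ over $\C^{N+1}$. It contains a copy of $\Omega$. In it, let $M$ be the connected component containing $\Omega$ of the open set where $x\in W$ and $\Psi\in W'$. This $M$ is Stein, because $W$ and $W'$ are convex. By analytic continuation, \eqref{e:Psi} holds on $M$, and $u$ has no zeros there.

Choose a linear subspace $V\subset\C^N$ of dimension $3$ with $V\cap Z=\{0\}$. The part $M_V$ of $M$ lying over $V\times\C$ is a closed complex submanifold of dimension $4$. It is therefore Stein, and $H_5(M_V;\Z)=0$. Let $S\subset V\cap W$ be a round $5$-sphere centered at $0$. The composite of
$$
S\longrightarrow M_V\;,\quad x\mapsto(x,\tau(x))\;,
$$
with the projection $M_V\to V$ is the inclusion of $S$. If that projection omitted $0$, then $S$ would be homologous to zero in $V\sm\{0\}$, which is false. Hence $M$ has a point lying over some $(0,t_0)$. Take the germs of $\Psi$ and $u$ at that point, and restrict them and~\eqref{e:Psi} to $t=t_0$.
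\end{proof}

\section{Transversely holomorphic equivalences}\label{s:equivalences}

\subsection{The case of germs}

For a germ of holomorphic map $(\C^n,0)\to(\C^n,0)$ with an isolated zero, let $\operatorname{mult}$ denote the colength of the ideal generated by its components. It equals the local topological degree. So it is multiplicative under composition, and its value is $1$ exactly for local biholomorphisms.

\begin{proof}[Proof of Theorem~\ref{mt:local}]
Let $\theta$ be the equivalence. Choose balls $W$ and $W'$ centered at $0$, where $v$ and $v'$ have no other zeros, with $\theta(W)\subset W'$. Let $\omega$ and $\omega'$ be the contractions of $dx_1\wedge\dots\wedge dx_n$ with $v$ and $v'$. Since $\theta$ induces biholomorphisms between transversals, Proposition~\ref{p:sliding} applies with $Z=\{0\}$, $F=\theta$ and $q=n-1$. We obtain $\psi^*\omega'=u\,\omega$, which means that
\begin{equation}\label{e:adj}
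\adj(D\psi)\cdot(v'\circ\psi)=u\,v\;,
\end{equation}
where $\adj$ is the adjugate matrix.

Suppose that $\psi(0)\ne0$. Let $y$ be a submersion defining the foliation of $v'$ around $\psi(0)$. Then the zero set of $v$ is the set where the $(n-1)\times n$ matrix $D(y\circ\psi)$ does not have maximal rank. Such a set has codimension at most $2$ at each of its points. This is impossible, because $n\ge3$ and $0$ is an isolated zero of $v$.

Thus $\psi(0)=0$. By~\eqref{e:adj}, the ideal of $v$ is contained in the ideal of $v'\circ\psi$. Hence $\psi$ has an isolated zero, and
$$
\operatorname{mult}(v)\ge\operatorname{mult}(v'\circ\psi)=\operatorname{mult}(v')\,\operatorname{mult}(\psi)\;.
$$
The same argument applied to $\theta^{-1}$ gives $\operatorname{mult}(v')\ge\operatorname{mult}(v)$. Therefore $\operatorname{mult}(\psi)=1$, and $\psi$ is an analytic equivalence by~\eqref{e:adj}.
\end{proof}

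\subsection{The case of projective foliations}

\begin{proof}[Proof of Theorem~\ref{mt:global}]
Let $\theta$ be the equivalence. Write $\FF=\FF_v$ and $\FF'=\FF_{v'}$, with degrees $d$ and $d'$. Let $\omega$ and $\omega'$ be the forms~\eqref{e:omega}, and let $Z\subset\C^{n+1}$ be the cone over $\Sing\FF$, whose codimension is $n\ge3$.

The map $\theta$ identifies the normal bundles of both foliations as complex vector bundles. It also induces an isomorphism between the second integral cohomology groups of their regular sets, which are generated by the hyperplane class. So $d+n=\pm(d'+n)$, and thus $d=d'$.

Next we lift $\theta$. Each regular point of $\FF'$ has a neighborhood $U_j$ such that, on $\pi^{-1}(U_j)$, there is a non-vanishing holomorphic first integral $\sigma_j$ of $v'$ that is homogeneous of degree $1$. To see this, suppose that $x_0\ne0$ at that point, and try $\sigma_j=x_0\,e^{k\circ\pi}$. The condition on $k$ is $\xi k=-v'(x_0)/x_0^{d}$, where $\xi=\pi_*(x_0^{1-d}v')$, and it can be solved in a flow box of $\xi$.

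The quotients $\sigma_j/\sigma_l$ are first integrals of $\FF'$. So their composites with $\theta\circ\pi$ form a holomorphic multiplicative cocycle on $\C^{n+1}\sm Z$. On this space, $H^1(\OO)$ and $H^2(\Z)$ vanish, and therefore so does $H^1(\OO^*)$. Hence the cocycle is of the form $c_j/c_l$, for non-vanishing holomorphic functions $c_j$. Define a continuous map $F:\C^{n+1}\sm Z\to\C^{n+1}\sm\{0\}$ by
$$
\pi\circ F=\theta\circ\pi\;,\qquad\sigma_j\circ F=c_j\;.
$$
If $y$ is a local submersion defining $\FF'$, then every local holomorphic first integral of $v'$ is a holomorphic function of $y\circ\pi$ and $\sigma_j$. So its composite with $F$ is holomorphic. Moreover~\eqref{e:forms} holds with the components of $y\circ\pi$. Now Proposition~\ref{p:sliding}, with $W=W'=\C^{n+1}$, gives $\psi^*\omega'=u\,\omega$ around $0$, with $u(0)\ne0$.

\begin{Cla}\label{cl:origin}
$\psi(0)=0$.
\end{Cla}

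Otherwise $\bar\psi=\pi\circ\psi$ is a holomorphic map from a neighborhood of $0$ to $\PP^n$. Outside $Z$, the equality $\psi^*\omega'=u\,\omega$ shows that $\bar\psi$ avoids $\Sing\FF'$, is transverse to $\FF'$, and pulls it back to $\pi^*\FF$. Let $L$ be any leaf of $\FF$, and let $x\in\pi^{-1}(L)$. For small $s\ne0$, the curve $s\mapsto\bar\psi(sx)$ is tangent to $\FF'$. If $\bar\psi(0)$ is a regular point, this curve lies in the plaque $\Gamma$ through $\bar\psi(0)$. If $\bar\psi(0)$ is singular, the curve is not constant, and parametrizes a separatrix $\Gamma$.

In both cases, $\bar\psi^{-1}(\Gamma)$ is analytic around $0$, and its part outside $Z$ is a smooth surface tangent to $\pi^*\FF$. The closure of this part is a germ of analytic surface tangent to $R$. Hence it is the germ of an algebraic cone of dimension $2$. It contains an open subset of $\pi^{-1}(L)$, so $L$ is algebraic. Since $L$ was arbitrary, this contradicts the hypothesis, and the claim is proved.

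Let $\psi_1=D\psi(0)$. By Claim~\ref{cl:origin}, and because $d=d'$, the terms of lowest degree in $\psi^*\omega'=u\,\omega$ give $\psi_1^*\omega'=u(0)\,\omega$. If $\psi_1(e)=0$ for some $e\ne0$, then $\iota_e\omega=0$, and all leaves of $\FF$ lie in lines through $\pi(e)$, contrary to the hypothesis. Thus $\psi_1$ is invertible, and it induces the required projective equivalence.
\end{proof}

\section{Leaves near an invariant hypersurface}\label{s:hypersurface}

Let $p$ be a hyperbolic singular point lying on a smooth invariant hypersurface $E$. All separatrices at $p$ are contained in $E$ except one, which is transverse to $E$.

\begin{Lem}\label{l:escape}
There are coordinates $(z,w)$ centered at $p$ in which $E=\{w=0\}$ and the transverse separatrix is $\{z=0\}$, and which have the following property for all small $r>0$. Every point with $0<|z|\le r$ and $|w|\le r$ can be joined to a point with $|z|=r$ by a path in its leaf, along which $|z|\le r$ and $|w|$ is constant.
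\end{Lem}

\begin{proof}
Straighten $E$ and the separatrix. After a linear change of $z$ and multiplication by a unit, a local generator of the foliation takes the form
$$
\dot w=iw\;,\qquad\dot z=\bigl(\diag(\lambda_j)+O(|z|+|w|)\bigr)\,z\;.
$$
By hyperbolicity, $\operatorname{Re}\lambda_j\ne0$ for all $j$. Follow this vector field in real time. Then $|w|$ is constant, and $Q=\sum_j\operatorname{Re}\lambda_j\,|z_j|^2$ satisfies $\dot Q\ge c\,|z|^2$ near $p$, for some $c>0$. Suppose that an orbit stays in $|z|\le r$ for all positive and negative times. Since $Q$ is bounded on it, $|z|^2$ is integrable. So the monotone function $Q$ tends to $0$ at both ends. Thus $Q\equiv0$, and $z\equiv0$.
\end{proof}

\begin{Cor}\label{c:algebraic}
Let $\FF$ be a foliation on $\PP^k$, $k\ge2$, with finite singular set and an invariant hyperplane $H$. Suppose that its singular points on $H$ are hyperbolic. Then the closure of every leaf contains a leaf lying in $H$, with the possible exception of finitely many algebraic leaves.
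\end{Cor}

\begin{proof}
Suppose that $\overline{L}$ contains no regular point of $H$. By Lemma~\ref{l:escape}, near $H$, the set $\overline{L}$ is contained in the union of the transverse separatrices. The regular points of $\overline{L}$ around which $\overline{L}$ is not a single plaque form a saturated set. This set is bounded in $\PP^k\sm H$, so it is empty. Hence $\overline{L}$ is an analytic curve outside $\Sing\FF$, and it is algebraic by the theorems of Remmert--Stein and Chow. It meets $H$, so it contains one of the finitely many transverse separatrices.
\end{proof}

\section{Foliations with an invariant flag}\label{s:flag}

Generic foliations of degree at least $2$ have no algebraic leaves \cite{LS}. We need the following version, with a prescribed foliation at infinity.

\begin{Lem}\label{l:no curves}
Let $k,d\ge2$. Let $X^0$ be a homogeneous vector field of degree $d$ on $\C^k$ such that all singular points of $\FF_{X^0}$ on $H=\PP^{k-1}$ are hyperbolic. Consider the vector fields
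$$
X=X^0+\rho R+Y\;,
$$
where $\rho$ is a homogeneous polynomial of degree $d-1$ and $Y$ is a polynomial vector field of degree less than $d$. For a dense set of pairs $(\rho,Y)$, the foliation of $X$ on $\PP^k=\C^k\cup H$ has only hyperbolic singular points, and has no algebraic leaf outside $H$.
\end{Lem}

\begin{proof}
Represent the singular points of $\FF_{X^0}$ by a set $S$ of $(d^k-1)/(d-1)$ vectors. For $p\in S$, write $(X^0+\rho R)(p)=\lambda_p(\rho)\,p$. Each $\lambda_p$ is a non-constant affine function of $\rho$. At the corresponding point of $H$, the eigenvalue transverse to $H$ is $-\lambda_p(\rho)$, and the other eigenvalues do not depend on $(\rho,Y)$. So, for almost every $\rho$, all these points are hyperbolic.

For almost every $\rho$, it is also true that, for every non-empty $S'\subset S$, the linear form
\begin{equation}\label{e:linear form}
q\mapsto\sum_{p\in S'}\frac{q(p)}{\lambda_p(\rho)}
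\end{equation}
on homogeneous polynomials of degree $d-1$ is not zero. Indeed, it is the logarithmic differential at $\rho$ of the non-constant polynomial $\prod_{p\in S'}\lambda_p$. Fix some $\rho$ with both properties. Then $X^0+\rho R$ vanishes only at $0$, so $X$ has $d^k$ zeros in $\C^k$, counted with multiplicity.

The pairs $(Y,x)$ with $X(x)=0$ are freely parametrized by $x$, the matrix $DX(x)$ and the terms of $Y$ of degree at least $2$. They form a manifold of the same dimension as the space of all $Y$, and the non-hyperbolic pairs have measure zero in it. Hence all zeros of $X$ are hyperbolic for almost every $Y$. We can further assume that the coefficients of $Y$ are algebraically independent over the algebraic closure $\mathbb{K}$ of the field generated by the coefficients of $X^0+\rho R$.

Now consider all triples $(Y,x,e)$, where $X(x)=0$ and $e$ is an eigendirection of $DX(x)$. They form an affine bundle over $\C^k\times\PP^{k-1}$. This is an irreducible variety defined over $\mathbb{K}$, again of the same dimension as the space of all $Y$. The $kd^k$ triples lying over our $Y$ are therefore generic points of it over $\mathbb{K}$. So they are permuted transitively by the field automorphisms of $\C$ that fix the coefficients of $X$.

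Let $\Gamma$ be the union of the invariant irreducible algebraic curves not contained in $H$, and suppose that $\Gamma\ne\emptyset$. Its branches at infinity are the transverse separatrices at the points of a non-empty subset $S'\subset S$. Thus $\Gamma$ is a curve of degree $|S'|$. It is preserved by the above automorphisms. Hence the total number $B$ of its branches at zeros of $X$ is either $0$ or $kd^k$.

On the normalization $\widetilde{\Gamma}$, the vector field $X$ has $B$ simple zeros in the affine part. At the point at infinity corresponding to $p\in S'$, there is a local parameter $w$ such that
\begin{equation}\label{e:infinity}
x=w^{-1}(p+O(w))\;,\qquad X=-w^{2-d}\,(\lambda_p(\rho)+O(w))\,\partial_w\;.
\end{equation}
Since $\widetilde{\Gamma}$ has at most $|S'|$ components, it follows that
$$
B=\chi(\widetilde{\Gamma})+(d-2)\,|S'|\le d\,|S'|\le d\,\frac{d^k-1}{d-1}<2d^k\le kd^k\;.
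$$
So $B=0$. Let $\vartheta$ be the meromorphic $1$-form on $\widetilde{\Gamma}$ with $\vartheta(X)=1$. For any homogeneous polynomial $q$ of degree $d-1$, the form $q\vartheta$ has poles only at infinity, with residues $-q(p)/\lambda_p(\rho)$ by~\eqref{e:infinity}. By the residue theorem, the form~\eqref{e:linear form} is zero, a contradiction.
\end{proof}

Fix linear subspaces $V_1\subset\dots\subset V_{n-1}=\C^n$, with $\dim V_k=k+1$ and $n\ge3$. Let $\ell\subset\PP^{n-1}$ be the line defined by $V_1$.

\begin{Prop}\label{p:flag}
Let $d\ge2$. Among the homogeneous vector fields of degree $d$ tangent to all $V_k$, there is a dense set of vector fields $v$ such that the singular points of $\FF_v$ are hyperbolic and the closure of every leaf contains $\ell$.
\end{Prop}

\begin{proof}
We prove the assertion for vector fields on $V_k$, by induction on $k$. For $k=1$, we only need $d+1$ simple singular points on $\ell$. For $k\ge2$, restriction to $V_{k-1}$ is a linear surjection between the corresponding spaces of vector fields, so it is open. After a small perturbation, we may thus assume that $v|_{V_{k-1}}$ satisfies the assertion.

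Take linear coordinates $(x,t)$ on $V_k$ with $V_{k-1}=\{t=0\}$, and write $v(t)=t\,q(x,t)$. In the chart $t=1$, the foliation $\FF_v$ is given by the polynomial vector field $v-qR$. Its part of degree $d$ is $v|_{V_{k-1}}-q(x,0)R$. Without changing $v|_{V_{k-1}}$, we can perturb freely both $q(x,0)$ and the terms of lower degree. By Lemma~\ref{l:no curves}, we can therefore assume that all singular points are hyperbolic and that no leaf in that chart is algebraic. By Corollary~\ref{c:algebraic}, the closure of every leaf contains a leaf in $\{t=0\}$, and hence it contains $\ell$.
\end{proof}

\section{Construction of the open sets}\label{s:open}

Let $n\ge3$, $d\ge2$ and $m=n-2$, and choose a sign $\pm$. Denote the coordinates of $\C^n$ by $(x_0,x_1,y_1,\dots,y_m)$, and put
$$
\zeta=x_1/x_0\;,\qquad z_j=y_j/x_0\;,\qquad w=x_0^{\pm1}\;.
$$
For the sign $+$, these are coordinates on the blow-up of $\C^n$ at $0$, and we let $E$ be the exceptional divisor. For the sign $-$, they are coordinates on $\PP^n$, and we let $E$ be the hyperplane at infinity. In both cases, $E\cong\PP^{n-1}$ has equation $w=0$. A homogeneous vector field $v$ of degree $d$ which is not a multiple of $R$ defines a foliation on that space, generated in our chart by $x_0^{1-d}v$. It leaves $E$ invariant and restricts to $\FF_v$ on $E$.

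Fix a marked admissible matrix $A_0=\diag(e^{2\pi i\alpha_1},\dots,e^{2\pi i\alpha_m},e^{2\pi i\lambda})$. Its first $m$ entries form a plain admissible matrix. We shrink the marked neighborhood $\WW$ so that its pairs restrict on $E$ to pairs in the plain one. Non-degenerate pairs then restrict to non-degenerate pairs. With $\sigma(y)=\sum_jy_j$, define
\begin{align*}
v^0&=x_0^{d-2}(x_1-x_0)\Bigl(x_1\,\partial_{x_1}+\sum_j\alpha_jy_j\,\partial_{y_j}\pm\lambda R\Bigr)\;,\\
v^s&=v^0+s\,x_0^{d-2}\Bigl(x_0(x_0+\sigma(y))\sum_j\partial_{y_j}\pm\sigma(y)\,R\Bigr)\;.
\end{align*}
The leaves of $v^s$ are given by
\begin{equation}\label{e:model}
\frac{dz_j}{d\zeta}=\frac{\alpha_jz_j}{\zeta}+s\,\frac{1+\sigma(z)}{\zeta(\zeta-1)}\;,\qquad
\frac{d\log w}{d\zeta}=\frac{\lambda}{\zeta}+s\,\frac{\sigma(z)}{\zeta(\zeta-1)}\;.
\end{equation}

For $v$ close to $v^0$, let $f_v$ and $g_v$ be the holonomy maps of the transversal $\{\zeta=1/2\}$, with coordinates $(z,w)$, obtained by lifting the positively oriented circles $|\zeta|=1/2$ and $|\zeta-1|=1/2$ to the leaves. By~\eqref{e:model}, $(f_{v^0},g_{v^0})=(A_0,\id)$. So there is an open ball $\NN$ centered at $v^0$, in the space of homogeneous vector fields of degree $d$, such that $(f_v,g_v)$ is defined on $D_4$ and belongs to $\WW$ for all $v\in\NN$. Let
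$$
\Delta=\{\zeta=1/2,\ |z|<1/2,\ w=0\}\subset E\;.
$$

\begin{Prop}\label{p:open}
There is a non-empty open set $\UU^\pm\subset\NN$ whose elements $v$ satisfy the following properties:
\begin{itemize}
\item[(a)] All singular points on $E$ of the foliation defined by $v$ are hyperbolic.
\item[(b)] Every leaf of $\FF_v$ meets $\Delta$.
\item[(c)] The pair $(f_v,g_v)$ is non-degenerate.
\end{itemize}
\end{Prop}

\begin{proof}
It is enough to prove the following two claims.

\begin{Cla}\label{cl:ab}
Properties~(a) and~(b) hold on a non-empty open subset of $\NN$.
\end{Cla}

The vector field $v^0$ is tangent to the subspaces $V_k=\{y_k=\dots=y_m=0\}$. So $\NN$ contains some $v$ as in Proposition~\ref{p:flag}. It satisfies~(b), because $\ell$ passes through the center of $\Delta$. Adding a small generic term $\rho R$ does not change $\FF_v$, and makes the eigenvalues transverse to $E$ generic. This gives~(a), which is an open condition.

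Surround the singular points of $\FF_v$ by small open balls with disjoint closures, and let $P$ be the compact complement of their union in $E$. No leaf of any foliation is contained in one of these balls, so every leaf meets $P$. Each point of $P$ is joined to $\Delta$ by a path in a leaf of $\FF_v$. This remains true for nearby points and nearby foliations. Since $P$ is compact, (b) holds around $v$.

\begin{Cla}\label{cl:c}
Property~(c) holds on an open dense subset of $\NN$.
\end{Cla}

The quantities $g_0(0)$, $G^{-1}$ and $\delta$ of Definition~\ref{d:nondeg} are holomorphic functions of $v\in\NN$. The numbers $\kappa_j$ are holomorphic on the set $\{\delta\ne0\}$, which is connected and dense unless it is empty. Separation is the non-vanishing of finitely many real analytic functions of them. So it suffices to find one element of $\NN$ satisfying~(c).

Take $v^s$ with $s\ne0$ small. On the disk $|\zeta-1|\le1/2$, the solutions of~\eqref{e:model} for $s=0$ are $z_j(\zeta)=(2\zeta)^{\alpha_j}z_j$ and $w(\zeta)=(2\zeta)^\lambda w$. By variation of constants and the residue theorem at $\zeta=1$, we get $g_{v^s}(z,w)=(g_0(z),we^{\beta(z)})$, with
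\begin{align*}
g_0(z)_j&=z_j+2\pi i\,s\,2^{-\alpha_j}\Bigl(1+\sum_l2^{\alpha_l}z_l\Bigr)+O(s^2)\;,\\
\beta(z)&=2\pi i\,s\sum_l2^{\alpha_l}z_l+O(s^2)\;.
\end{align*}
The linearizing map of $f_{v^s}$ is $\id+O(s)$, so the same expansions hold for the normal form. They give Definition~\ref{d:nondeg}-(i) and $\delta\ne0$.

The system~\eqref{e:model} is affine in $(z,\log w)$. Hence its holonomy maps, and also the linearizing map, have first component affine in $z$ and independent of $w$. Thus $g_0$ is affine in the normal form, all $\delta_j$ vanish, and the numbers $\kappa_j=\mu_j$ are separated by~(C).
\end{proof}

\begin{Cor}\label{c:dense}
For $v\in\UU^\pm$, all leaves of $\FF_v$ are dense in $E$.
\end{Cor}

\begin{proof}
By~(b), (c) and Proposition~\ref{p:two}-(ii), the closure of any leaf contains $\Delta$. By~(b) again, it contains every leaf.
\end{proof}

\section{Proof of the rigidity theorems}\label{s:rigidity}

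\begin{proof}[Proof of Theorem~\ref{mt:projective}]
Apply Section~\ref{s:open} in dimension $n+1$. The foliations $\FF_v$ with $v\in\UU^+$ form a non-empty open set of foliations of degree $d$ on $\PP^n$. Let $\theta$ be a topological equivalence from one of them to a foliation $\FF'$. Both singular sets are finite.

The restrictions of $f_v$ and $g_v$ to $E$ are holonomy maps of $\FF_v$, and form a non-degenerate plain pair. Apply Proposition~\ref{p:two}-(i) to the \'etal\'e morphism induced by $\theta$. After composing $\theta$ with complex conjugation if necessary, we find that $\theta$ is transversely holomorphic at the points of $\Delta$. By~(b), this holds at all regular points. The leaves of $\FF_v$ are not algebraic by Corollary~\ref{c:dense}, and Theorem~\ref{mt:global} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:polynomial}]
Let $X$ be a polynomial vector field whose part of highest degree is $v\in\UU^-$, and let $\FF$ be its foliation on $\PP^n$. On $E$, it has the same leaves, singular points and eigenvalues as the foliation of $v$. By~(a), $v$ vanishes only at $0$, so $\Sing\FF$ is finite.

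The vector field $\epsilon^dX(x/\epsilon)$ defines a foliation linearly equivalent to $\FF$. As $\epsilon\to0$, its generator in the chart $(\zeta,z,w)$ converges to that of $v$, uniformly on compact sets. Since non-degeneracy is open, we can therefore assume that the two holonomy maps of $\FF$ over the circles of Section~\ref{s:open} form a non-degenerate marked pair.

Let $\theta$ be a topological equivalence from $\FF$ to $\FF'$. By Proposition~\ref{p:two}-(i), up to complex conjugation, $\theta$ is transversely holomorphic at the points of $\{1/2\}\times(D_{1/2}\sm E)$. By Riemann's extension theorem, the same holds at the points of $\Delta$, and then on all leaves in $E$ by~(b). So it holds on every leaf that accumulates on a leaf in $E$. By Corollary~\ref{c:algebraic}, the remaining leaves lie in an algebraic curve. Thus $\theta$ is transversely holomorphic everywhere. Corollary~\ref{c:dense} and Theorem~\ref{mt:global} now show that $\FF$ is rigid.

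Finally, $E$ is the only invariant hyperplane of $\FF$. Any other one would meet $E$ in an invariant proper subspace of positive dimension, contradicting Corollary~\ref{c:dense}. So, if $E$ is invariant by $\FF'$, then the projective equivalence preserves $E$, and it is affine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:germs}]
Let $X$ be a germ whose part of lowest degree is $v\in\UU^+$, and let $\theta$ be a topological equivalence from $X$ to another germ $X'$. By~(a), the zero of $X$ is isolated, and so is the zero of $X'$. Blow up the origin in the source. On $E$, the foliation of $X$ has the same leaves, singular points and eigenvalues as that of $v$.

Replace $X$ by $\epsilon^{-d}X(\epsilon x)$ with $\epsilon$ small. As in the previous proof, its two holonomy maps form a non-degenerate marked pair. Moreover, the paths that define them lie in the domain of $\theta$, as long as they are not in $E$. No extension of $\theta$ to $E$ is needed to apply Proposition~\ref{p:two}-(i). Hence, up to complex conjugation, the open saturated set $U$ where $\theta$ is transversely holomorphic contains $\{1/2\}\times(D_{1/2}\sm E)$.

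By~(b), any regular point of $E$ is joined to $\Delta$ by a path in its leaf. Lifting this path to nearby leaves, we see that the point has a neighborhood whose part outside $E$ lies in $U$. Now let $p\in E$ be a singular point, and use the coordinates of Lemma~\ref{l:escape}. The compact set $\{|z|=r,\ w=0\}$ consists of regular points. So $U$ contains all points with $|z|=r$ and $w\ne0$ small enough. By that lemma, $U$ contains all points close to $p$ that lie neither in $E$ nor in the transverse separatrix.

Since $E$ is compact, $U$ contains a punctured neighborhood of $0\in\C^n$ with finitely many analytic curves removed. By Riemann's extension theorem, it contains the whole punctured neighborhood. The result follows from Theorem~\ref{mt:local}.
\end{proof}

\section{Examples}\label{s:examples}

\begin{exmp}\label{ex:plane}
Theorem~\ref{mt:local} fails for $n=2$. It is well known that the germs of the functions $xy(x-y)(x-\lambda y)$, $\lambda\ne0,1$, are all equal up to homeomorphisms of $(\C^2,0)$. These homeomorphisms are transversely holomorphic equivalences between the corresponding Hamiltonian vector fields. But the cross-ratio of the tangents to the four separatrices, up to permutation, is an analytic invariant. By adding a third variable $z$ with $\dot z=0$, we see that the zeros in Theorem~\ref{mt:local} must also be assumed to be isolated.
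\end{exmp}

\begin{exmp}\label{ex:linear}
The following construction, from \cite{CKP}, shows that Theorem~\ref{mt:germs} fails for $d=1$. Let $\lambda_1,\dots,\lambda_n\in\C^*$ with $\lambda_1/\lambda_2\notin\R$, and let $M$ be a real linear automorphism of $\C$ close to the identity. Define $\lambda'_j$ by $M(2\pi i/\lambda_j)=2\pi i/\lambda'_j$. Each map $e^{\lambda_jt}\mapsto e^{\lambda'_jM(t)}$ is well defined on $\C^*$, and extends to a homeomorphism of $\C$. The product of these maps is a topological equivalence between $\sum_j\lambda_jx_j\partial_{x_j}$ and $\sum_j\lambda'_jx_j\partial_{x_j}$. The ratio $\lambda'_1/\lambda'_2$ varies with $M$.
\end{exmp}

\section{Open problems}\label{s:problems}

\begin{prob}\label{pb:dense}
For $n\ge3$ and $d\ge2$, are the vector fields with a rigid foliation dense among the polynomial vector fields of degree $d$ on $\C^n$? By Theorem~\ref{mt:global}, the remaining difficulty lies in the transverse dynamics. A test case is given by the quadratic vector fields on $\C^3$ whose foliation at infinity is close to the Jouanolou foliation. The same question can be asked for germs.
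\end{prob}

\begin{prob}
In \cite{AM}, the smooth map is obtained from the continuous one by a foliated homotopy. Theorems~\ref{mt:local} and~\ref{mt:global} only assert the existence of a holomorphic equivalence. Is it joined to the given homeomorphism by a homotopy along the leaves?
\end{prob}

\begin{prob}
Is there a version of Theorem~\ref{mt:polynomial} for homeomorphisms of $\C^n$ that do not extend to $\PP^n$? Proposition~\ref{p:two} still applies in that situation, but polynomial automorphisms would have to be allowed in the conclusion.
\end{prob}

\end{document}
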